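\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\O{\mathcal O}
\def\G{\mathcal G}
\def\N{\mathcal N}
\def\V{\mathcal V}
\def\H{\mathcal H}
\def\D{\mathbf D}
\def\F{\mathbf F}
\def\u{\mathbf u}
\def\v{\mathbf v}
\def\w{\mathbf w}
\def\y{\mathbf y}
\def\z{\mathbf z}
\def\f{\mathbf f}
\def\s{\mathbf s}
\def\q{\mathbf q}
\def\sg{\boldsymbol\sigma}
\def\ps{\boldsymbol\psi}
\def\mm{\mathfrak m}
\def\Av{\mathsf M}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
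\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Homogenization in Lipschitz and H\"older domains]{Homogenization of higher-order elliptic equations in Lipschitz and H\"older domains:\\ sharp operator error estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\O\subset\R^d$ be a bounded domain of class $C^{0,\kappa}$, $0<\kappa\le1$. We consider a coercive selfadjoint operator $b(\D)^*g(x/\eps)b(\D)$ of order $2p\ge2$ in $L_2(\O;\C^n)$, with the Neumann or the Dirichlet conditions. The matrix $g$ is periodic, bounded, and uniformly positive. We prove that the resolvent at a point $\zeta$ differs from the effective resolvent by $O(\eps^\kappa|\zeta|^{-1+1/2p})$ in the operator norm. In particular, the sharp order $O(\eps)$ holds in every Lipschitz domain, with no logarithmic factor and no regularity assumption on the effective problem. In that case it holds even in the norm of operators from the dual of $H^{p-1}$ to $H^{p-1}$. For the Neumann problem and $d\ge3$, the exponent $\kappa$ is optimal for each $\kappa\in(0,1]$.
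\end{abstract}
\maketitle

\section*{Introduction}
\setcounter{section}{0}

This paper is about the way in which the error of periodic homogenization depends on the smoothness of the boundary. We deal with the operators
\begin{equation}\label{0.1}
b(\D)^*g(x/\eps)b(\D),\qquad b(\D)=\sum_{|\alpha|=p}b_\alpha\D^\alpha,\quad\eps>0,
\end{equation}
where $g$ is a periodic positive matrix with bounded measurable entries.

\subsection{Operator error estimates in $\R^d$ and in smooth domains}
For $p=1$, Birman and Suslina \cite{BSu1} proved that the resolvent of \eqref{0.1} in $L_2(\R^d)$ is within $O(\eps)$ of the effective resolvent in the operator norm. Another approach is due to Zhikov and Pastukhova \cite{ZhPas}. For higher orders and for more accurate approximations, see \cite{BSu2,KuSu,Pas1,Pas2}.

Let $A_{N,\eps}$ be the operator \eqref{0.1} in a bounded domain $\O$ with the Neumann conditions, and let $A_N^0$ be the effective operator. Our starting point is the following theorem of Suslina \cite{Su}. If $\partial\O\in C^{2p}$ and $b(\xi)$ has maximal rank for $0\ne\xi\in\C^d$, then for small $\eps$
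\begin{equation}\label{0.2}
\|(A_{N,\eps}-\zeta I)^{-1}-(A_N^0-\zeta I)^{-1}\|_{L_2(\O)\to L_2(\O)}\le C(\arg\zeta)\,\eps|\zeta|^{-1+1/2p},\qquad|\zeta|\ge1 .
\end{equation}
The same paper gives an approximation with a corrector in $H^p(\O)$ with error $O(\eps^{1/2})$. The Dirichlet problem was treated in \cite{SuD}. The proofs need the effective solution $\u_0$ to lie in $H^{2p}(\O)$, which fails already in polygons.

\subsection{Estimates in nonsmooth domains}
In a Lipschitz domain, the order $O(\eps)$ was obtained under the additional assumption $\u_0\in H^{p+1}(\O)$; see \cite{KLS,Sh,Xu} for $p=1$ and \cite{NSX} for higher orders. Without this assumption, the best estimates known to us contain a logarithm. For symmetric second order systems with H\"older continuous coefficients, Kenig, Lin, and Shen \cite{KLS} proved the bound $O(\eps|\ln\eps|^{1/2+\delta})$, $\delta>0$. For measurable coefficients, Q.~Xu \cite{Xu} obtained $O(\eps|\ln\eps|)$. Niu and Y.~Xu \cite[Theorem~1.4]{NX} proved the bound $O(\eps|\ln\eps|)$ in $H^{p-1}$ for the symmetric higher-order Dirichlet problem. These papers also allow nonzero boundary data, which we do not consider. Senik \cite{Se1,Se2} studied locally periodic second order operators in Lipschitz domains; there the rate is expressed through the regularity assumed of the effective problem.

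\subsection{Main results}
We prove that \eqref{0.2} holds \emph{in every bounded Lipschitz domain}, for all $p\ge1$ and all $\eps>0$, under the same assumptions on $b$ and $g$. The same is true for the Dirichlet problem. As far as we know, this is new also for $p=1$. The order $O(\eps)$ persists in the norm of operators from $H^{p-1}(\O)^*$ to $H^{p-1}(\O)$. We also extend the $H^p$-approximation to Lipschitz domains, with a different smoothing in the corrector.

Next, we go below Lipschitz regularity. If $\O$ is of class $C^{0,\kappa}$, $0<\kappa\le1$, and the form is coercive, then
\begin{equation}\label{0.3}
\|(A_{N,\eps}-\zeta I)^{-1}-(A_N^0-\zeta I)^{-1}\|_{L_2(\O)\to L_2(\O)}\le C(\arg\zeta)\,\eps^\kappa|\zeta|^{-1+1/2p},\qquad|\zeta|\ge1 .
\end{equation}
For $d\ge3$ and every $p$ and $\kappa$, the power of $\eps$ here cannot be increased. Thus the Lipschitz class is the widest class in the H\"older scale for which \eqref{0.2} is true. Without coercivity, norm convergence of the resolvents can fail even in a cube.

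\subsection{Method}
Let $\sg$ be the function $b(\D)\u_0$ extended by zero to $\R^d$. In an arbitrary domain, we bound the error by two quantities. The first is the square of the $L_2$-modulus of continuity of $\sg$ at scale $\eps$, together with a boundary layer term. The second is $\eps$ times a regularized form $(\partial_j\sg,\sg')$, where $\sg'$ comes from the dual problem. This step is a symmetric version of the duality argument in \cite{Su}. The cut-off in the corrector follows \cite{Sh,Xu}, and the second quantity corresponds to the nonoscillating term of the corrector in \cite{BSu2}.

The first quantity is estimated by translations, as in Savar\'e's paper \cite{Sa}. For $\kappa<1$ this controls the second quantity as well. For $\kappa=1$ it gives only a logarithmic bound, and a cancellation is needed. We apply the Rellich identity to primitives of $\partial_j\u_0$ along all directions of a cone. This shows that, locally and up to smoother terms, $\sg$ is a layer potential with an odd kernel and an $L_2$-density. The form $(\partial_j\sg,\sg')$ then has an \emph{odd} symbol of degree $-1$, and the Coifman--McIntosh--Meyer theorem bounds it. Rellich identities for primitives in a transversal direction were used by Pipher and Verchota \cite{PV}. The resulting inequality is akin to Dahlberg's bilinear estimate \cite{Da}.

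\subsection{Plan of the paper}
Section~1 describes the operators and the domains, and Section~2 collects the tools. In Section~3 we state the theorems and reduce them to estimates for $\sg$. These are proved in Sections~4 and~5. The proofs of the upper bounds are completed in Section~6. Section~7 contains the examples.

\subsection{Notation}
We assume that $d\ge2$ and put $\D=-i\nabla$, $\R_+=[0,\infty)$. The inner product in $\C^k$ is $\langle\cdot,\cdot\rangle$. By $(\cdot,\cdot)$ and $\|\cdot\|$ we mean the inner product and the norm in $L_2$ over the set where the functions are given. The Fourier transform is $\wh a(\xi)=\int e^{-i\langle x,\xi\rangle}a(x)\,dx$. The space $H^s(\O)$ consists of the functions whose derivatives of order at most $s$ lie in $L_2(\O)$. Its antidual is denoted by $\H^{-s}$. Every $\F\in\H^{-s}$ can be written as
\begin{equation}\label{0.4}
(\F,\ps)=\sum_{|\beta|\le s}(\F_\beta,\D^\beta\ps),\qquad\F_\beta\in L_2(\O),
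\end{equation}
with $\sum\|\F_\beta\|^2=\|\F\|_{\H^{-s}}^2$. For $\zeta=|\zeta|e^{i\varphi}\notin\R_+$ we put $c(\varphi)=|\sin\varphi|^{-1}$ if $\re\zeta>0$, and $c(\varphi)=1$ otherwise.

\section{The operators in a bounded domain}

\subsection{The class of operators. The effective matrix}
Let $\Gamma\subset\R^d$ be a lattice with cell $\Omega$ centered at the origin. Let $\wt\Gamma$ be the dual lattice, and let $2r_0$ be the length of its shortest nonzero vector. For a $\Gamma$-periodic function $\phi$ we write $\phi^\eps(x)=\phi(x/\eps)$ and denote its mean value by $\Av(\phi)$.

Let $g$ be a $\Gamma$-periodic Hermitian $(m\times m)$-matrix-valued function with $g>0$ and $g,g^{-1}\in L_\infty$. Let $p\ge1$, and let $b_\alpha$, $|\alpha|=p$, be complex $(m\times n)$-matrices such that $b(\xi)=\sum b_\alpha\xi^\alpha$ satisfies
\begin{equation}\label{1.1}
\rank b(\xi)=n,\qquad0\ne\xi\in\R^d .
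\end{equation}
Let $\Lambda\in H^p_{\rm loc}$ be the periodic solution with zero mean of the equation $b(\D)^*g(b(\D)\Lambda+\mathbf 1_m)=0$. Put
\[
\wt g=g(b(\D)\Lambda+\mathbf 1_m),\qquad g^0=\Av(\wt g).
\]
Testing the equation with $\Lambda$ gives
\begin{equation}\label{1.2}
g^0=\Av\bigl((b(\D)\Lambda+\mathbf 1_m)^*\wt g\bigr).
\end{equation}
The matrix $g^0$ is positive, $|g^0|\le\|g\|_{L_\infty}$, and $|(g^0)^{-1}|\le\|g^{-1}\|_{L_\infty}$. The norm $\|\Lambda\|_{H^p(\Omega)}$ is controlled by $b$, $\Gamma$, and $\|g^{\pm1}\|_{L_\infty}$; see \cite[Sections~1 and~3]{Su}.

\subsection{Domains}\label{sec1.2}
Let $0<\kappa\le1$ and $0<r\le1\le M$. A \emph{graph domain} is a set
\[
\G=\{x:\langle x,e\rangle>\vartheta(x')\},\qquad|\vartheta(x')-\vartheta(y')|\le M|x'-y'|^\kappa,
\]
where $e$ is a unit vector and $x'=x-\langle x,e\rangle e$. A bounded domain $\O$ is \emph{of type $(\kappa,r,M)$} if for every ball $B$ of radius $r$ meeting $\partial\O$ there is a graph domain $\G$ with $\O\cap B=\G\cap B$. For a ball $B\subset\O$, we take for $\G$ a half-space that contains $B$ and touches it. A domain is \emph{of class $C^{0,\kappa}$} if it is of type $(\kappa,r,M)$ for some $r$ and $M$. If $\O$ is of type $(1,r,M)$, then so is $\tau\O$ for every $\tau\ge1$.

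We fix balls $B_i$ of radius $r$, centered at the points of a fine cubic lattice, and real functions $\eta_i\in C_0^\infty(\frac12B_i)$ with $\sum\eta_i^2=1$. We choose the $\eta_i$ to be translates of one function.

\subsection{Statement of the problem. Coercivity}
Let $\dagger\in\{N,D\}$, $\V_N(\O)=H^p(\O;\C^n)$, and $\V_D(\O)=H^p_0(\O;\C^n)$.

\begin{condition}\label{cond}
There is a constant $C_0$ such that
\begin{equation}\label{1.3}
\|\u\|_{H^p(\O)}\le C_0\bigl(\|b(\D)\u\|+\|\u\|\bigr),\qquad\u\in\V_\dagger(\O).
\end{equation}
\end{condition}

For $\dagger=D$ this follows from \eqref{1.1} by the Fourier transform, with $C_0$ independent of $\O$. For $\dagger=N$ and a Lipschitz domain, it is equivalent to the assumption of \cite{Su}:
\begin{equation}\label{1.4}
\rank b(\xi)=n,\qquad0\ne\xi\in\C^d;
\end{equation}
see Lemma~\ref{korn}. For $\dagger=N$ and $\kappa<1$, it holds, for instance, for $b(\D)\u=(\D^\alpha\u)_{|\alpha|=p}$. Indeed, the embedding $H^p(\O)\subset H^{p-1}(\O)$ is compact in bounded domains with continuous boundary \cite[Chapter~1]{Ne}.

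Let $A_{\dagger,\eps}$ and $A_\dagger^0$ be the selfadjoint operators in $L_2(\O;\C^n)$ defined by the closed forms
\[
a_\eps[\u,\v]=(g^\eps b(\D)\u,b(\D)\v),\qquad a^0[\u,\v]=(g^0b(\D)\u,b(\D)\v),\qquad\u,\v\in\V_\dagger(\O).
\]
We write $R_\eps(\zeta)=(A_{\dagger,\eps}-\zeta I)^{-1}$ and $R_0(\zeta)=(A_\dagger^0-\zeta I)^{-1}$. The weak formulation extends these operators to $\H^{-p}$.

Constants $C,c>0$ may depend on $d,p,m,n,b,\Gamma$, $\|g^{\pm1}\|_{L_\infty}$, and the type of the domain. For $\kappa<1$ they may also depend on $\O$ and $C_0$. They never depend on $\eps$ or $\zeta$.

\section{Auxiliary statements}

\subsection{Smoothing}
For $k\in C_0^\infty(\R^d)$ put $k_\eps=\eps^{-d}k(\cdot/\eps)$. For $a\in L_2(\R^d)$ put
\[
T_ha=a(\cdot+h),\qquad\mm_\delta(a)=\sup_{|h|\le\delta}\|T_ha-a\|.
\]
Clearly, $\mm_{t\delta}\le(t+1)\mm_\delta$. Averaging $\|T_ha-a\|^2$ over $|h|\le\delta$, we get
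\begin{equation}\label{2.1}
\int_{|\xi|\ge t/\delta}|\wh a(\xi)|^2\,d\xi\le C(t)\,\mm_\delta(a)^2,\qquad t>0.
\end{equation}

\begin{lemma}\label{L1}
Let $\phi\in L_2(\Omega)$ be periodic and $k\in C_0^\infty(\R^d)$. Then $\|\phi^\eps(k_\eps*a)\|\le C(k)\|\phi\|_{L_2(\Omega)}\|a\|$. If $\int k=0$, then $\|a\|$ can be replaced by $\mm_\eps(a)$.
\end{lemma}

\begin{proof}
By scaling, we may take $\eps=1$. Let $k$ be supported in a ball $U$ centered at $0$. Then $|k*a(x)|^2\le C\int_{x+U}|a|^2$. If $\int k=0$, we also have
\[
|k*a(x)|^2\le C\int_{x+U}\int_{x+U}|a(y)-a(y')|^2\,dy\,dy'.
\]
It remains to multiply by $|\phi(x)|^2$ and integrate in $x$.
\end{proof}

The next lemma is a variant, for nonsmooth functions, of a property of the Steklov smoothing used by Pastukhova \cite{Pas1}.

\begin{lemma}\label{L2}
Let $\phi\in L_1(\Omega)$ be periodic. Let $k,k'\in C_0^\infty(\R^d)$ have Fourier transforms vanishing on $\wt\Gamma\setminus\{0\}$. Then, for $a,a'\in L_2(\R^d)$,
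\[
\Bigl|\int(\phi^\eps-\Av(\phi))\,(k_\eps*a)\,\overline{(k'_\eps*a')}\,dx\Bigr|\le C(k,k')\|\phi\|_{L_1(\Omega)}\,\mm_\eps(a)\,\mm_\eps(a').
\]
\end{lemma}

\begin{proof}
We may assume that $\eps=1$, $\Av(\phi)=0$, and $\|\phi\|_{L_1(\Omega)}=1$. The integral equals
\[
\mathcal B[a,a']=\iint W(x,y)a(x)\overline{a'(y)}\,dx\,dy,\qquad W(x,y)=\int\phi(w)k(w-x)\overline{k'(w-y)}\,dw.
\]
The kernel $W$ is bounded and vanishes for $|x-y|>C$. By the Poisson formula, the periodizations of $k$ and $k'$ are constant. Hence $\int W\,dx=\int W\,dy=0$. We may therefore replace $a(x)$ by $a(x)-a(y)$, or $a'(y)$ by $a'(y)-a'(x)$, which gives
\[
|\mathcal B[a,a']|\le C\min\{\mm_1(a)\|a'\|,\ \|a\|\mm_1(a')\}.
\]
Let $\Pi$ be the Fourier projection onto $|\xi|\le r_0/2$. The function $(k*\Pi a)\overline{(k'*\Pi a')}$ is integrable and has spectrum in $|\xi|\le r_0$. Its periodization is thus constant, and $\mathcal B[\Pi a,\Pi a']=0$. So
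\[
\mathcal B[a,a']=\mathcal B[(I-\Pi)a,a']+\mathcal B[\Pi a,(I-\Pi)a'].
\]
Now use \eqref{2.1} and the inequality $\mm_1(\Pi a)\le\mm_1(a)$.
\end{proof}

Fix $0\le\rho_0\in C_0^\infty(\R^d)$ with integral $1$, and put $\rho=|\Omega|^{-1}\chi_\Omega*\rho_0$; here $\chi$ denotes an indicator function. Then $\wh\rho=0$ on $\wt\Gamma\setminus\{0\}$, so Lemma~\ref{L2} applies to all derivatives of $\rho$. Choose $r_1\ge1$ such that $\rho$ is supported in $|x|\le r_1$, and put $\O_\eps=\{x\in\O:\dist(x,\partial\O)>2r_1\eps\}$. For $\sg\in L_2(\O;\C^m)$, \emph{always extended by zero}, define
\[
J_\eps\sg=\rho_\eps*(\chi_{\O_\eps}\sg)\in C_0^\infty(\O),\qquad\omega_\eps(\sg)=\mm_\eps(\sg)+\|\sg\|_{L_2(\O\setminus\O_\eps)}.
\]
We have $\omega_\eps(\sg)\le3\|\sg\|$ and $\mm_\eps(\chi_{\O_\eps}\sg)\le2\omega_\eps(\sg)$. Together with Lemma~\ref{L1}, this gives, for $0<\eps\le1$,
\begin{gather}
\|\sg-J_\eps\sg\|\le C\omega_\eps(\sg),\qquad\|\phi^\eps\eps^{|\gamma|}\D^\gamma J_\eps\sg\|\le C_\gamma\|\phi\|_{L_2(\Omega)}\,\omega_\eps(\sg)\quad(\gamma\ne0),\label{2.2}\\
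\|\eps^p\Lambda^\eps J_\eps\sg\|_{H^s}\le C\eps^{p-s}\|\sg\|,\qquad s=0,\dots,p.\label{2.3}
\end{gather}

\subsection{A potential for the flux}
Put $l=2pn$ and $b^+(\xi)=\sum b_\alpha^*\xi^\alpha$, so that $b^+(\D)=b(\D)^*$. As in \cite{VS}, consider the homogeneous matrix polynomial of degree $l$
\[
\Xi=\det(b^+b)\mathbf 1_m-b\,\adj(b^+b)\,b^+ .
\]
Then $b^+\Xi=0$. By \eqref{1.1} and Fourier series, the equation $\det(b^+b)(\D)\Psi=\wt g-g^0$ has a periodic solution with $\Av(\Psi)=0$ and $\|\Psi\|_{H^l(\Omega)}\le C$. Since $b(\D)^*(\wt g-g^0)=0$, also $b(\D)^*\Psi=0$. Thus
\begin{equation}\label{2.4}
\Xi(\D)\Psi=\wt g-g^0,\qquad b(\D)^*\Xi(\D)=0.
\end{equation}

\subsection{Integral representations in a cone}\label{sec2.3}
Let $\G$ be a graph domain with $\kappa=1$ and outer normal $\nu$. Put $\mathcal C=\{y:\langle y,e\rangle\ge2M|y'|\}$. For a unit vector $\theta\in\mathcal C$ we have
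\begin{equation}\label{2.5}
-\langle\theta,\nu\rangle\ge c\ \text{ a.e. on }\partial\G;\qquad x+t\theta\in\G,\ \ \dist(x+t\theta,\partial\G)\ge ct\quad(x\in\overline\G,\ t>0).
\end{equation}
For $k\ge1$, let $\mathcal P_k$ be the class of kernels that are smooth outside $0$, supported in $\mathcal C$, and homogeneous of degree $k-d$. For $w\in C_0^\infty(\R^d)$ put $P\star w(x)=\int P(y)w(x+y)\,dy$. The values of $P\star w$ on $\overline\G$ depend only on $w|_\G$.

Average Taylor's formula $w(x)=\frac{(-1)^k}{(k-1)!}\int_0^\infty t^{k-1}\partial_\theta^kw(x+t\theta)\,dt$ over $\theta$, with a smooth weight supported in $\mathcal C\cap\mathbb S^{d-1}$. This gives Sobolev's representation
\begin{equation}\label{2.6}
w=\sum_{|\beta|=k}P_\beta\star\partial^\beta w,\qquad P_\beta\in\mathcal P_k.
\end{equation}
Let $P\in\mathcal P_k$, $|\gamma|=k$, and $\gamma_j\ge1$. Integrating by parts $k-1$ times, we find $P'\in\mathcal P_1$ such that
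\begin{equation}\label{2.7}
P\star\partial^\gamma w(x)=P'\star\partial_jw(x)=\int_{\mathbb S^{d-1}}P'(\theta)\int_0^\infty\partial_jw(x+t\theta)\,dt\,d\theta .
\end{equation}

The following fact is classical \cite{Sm,Ne}. We recall Smith's argument because we need to control the constant.

\begin{lemma}\label{korn}
Let $\O$ be of type $(1,r,M)$ and $\dagger=N$. Then \eqref{1.3} is equivalent to \eqref{1.4}, and $C_0$ can be chosen depending only on $b$, $r$, and $M$.
\end{lemma}

\begin{proof}
If $b(\xi)\mathbf c=0$ with $0\ne\xi\in\C^d$ and $\mathbf c\ne0$, then the functions $\exp(it\sum\xi_jx_j)\mathbf c$ violate \eqref{1.3} for large $t$.

Assume \eqref{1.4}. By the Nullstellensatz, the $(n\times n)$-minors of $b(\xi)$ generate an ideal containing all monomials of some degree $p+k$, $k\ge1$. By Cramer's rule, for $|\gamma|=p+k$ we have $\xi^\gamma\mathbf 1_n=Z_\gamma(\xi)b(\xi)$ with a homogeneous matrix polynomial $Z_\gamma$ of degree $k$. Let $\z\in C_0^\infty(\R^d)$ and $|\alpha|=p$. Then \eqref{2.6} and \eqref{2.7} give
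\[
\partial^\alpha\z=\sum_j\partial_j\bigl(P'_{\alpha j}\star\chi_\G b(\D)\z\bigr)\quad\text{in }\G,
\]
where the entries of $P'_{\alpha j}$ lie in $\mathcal P_1$. The operators $\partial_jP'_{\alpha j}\star$ are Fourier multipliers whose symbols are smooth on the sphere and homogeneous of degree $0$. Hence $\|\partial^\alpha\z\|_{L_2(\G)}\le C\|b(\D)\z\|_{L_2(\G)}$. By density this holds for $\z=\eta_i\u$, and summation gives
\[
\|\u\|_{H^p(\O)}\le C(\|b(\D)\u\|+\|\u\|_{H^{p-1}(\O)}).
\]
Finally, Stein's extension \cite[Chapter~VI]{St}, applied to each $\eta_i\u$, gives $\|\u\|_{H^{p-1}}\le\delta\|\u\|_{H^p}+C_\delta\|\u\|$ for every $\delta>0$.
\end{proof}

\subsection{Three known results}\label{sec2.4}
We shall use the following facts.

(A) For a bounded Lipschitz domain $\O$ there are $r$, $M$, and $C^\infty$-domains $\O^{(k)}\subset\O$ with the following properties. The domain $\O$ and all $\O^{(k)}$ are of type $(1,r,M)$, and each compact subset of $\O$ lies in $\O^{(k)}$ for large $k$; see \cite[Theorem~1.12]{Ve}. For $\kappa=1$ we always choose $r$ and $M$ in this way. The same numbers serve for all $\tau\O$, $\tau\ge1$.

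(B) If $\partial\O\in C^\infty$, Condition~\ref{cond} holds, and $\F\in C_0^\infty(\O)$, then $R_0(-1)\F\in C^\infty(\overline\O)$. This is the regularity theorem for coercive variational problems; see \cite[Chapter~4]{Ne}. We use it only qualitatively.

(C) Let $\mathcal K\in C^\infty(\R^d\setminus\{0\})$ be odd and homogeneous of degree $1-d$, and let $\G$ be a graph domain with $\kappa=1$. Then the integral operators with kernels $\mathcal K(x-y)\chi_{\{|x-y|>\eps\}}$ are bounded in $L_2(\partial\G)$ uniformly in $\eps$. The bound depends only on $d$, $M$, and finitely many derivatives of $\mathcal K$ on $\mathbb S^{d-1}$; see \cite{CMM,CDM}.

\section{The results. The first step of the proof}

\subsection{Approximation of the resolvent}

\begin{theorem}\label{T1}
Let $\O$ be a bounded domain of class $C^{0,\kappa}$, $0<\kappa\le1$. Let $\dagger\in\{N,D\}$, and let Condition~\textup{\ref{cond}} hold. Then for $\eps>0$ and $\zeta=|\zeta|e^{i\varphi}\in\C\setminus\R_+$, $|\zeta|\ge1$,
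\begin{equation}\label{3.1}
\|R_\eps(\zeta)-R_0(\zeta)\|_{L_2(\O)\to L_2(\O)}\le Cc(\varphi)^2\eps^\kappa|\zeta|^{-1+1/2p}.
\end{equation}
\end{theorem}

We define the corrector by $K(\zeta;\eps)=\Lambda^\eps J_\eps b(\D)R_0(\zeta)$.

\begin{theorem}\label{T2}
Let $\O$ be a bounded Lipschitz domain. If $\dagger=N$, assume \eqref{1.4}. Let $\zeta$ be as in Theorem~\textup{\ref{T1}}. Then for $\eps>0$ and all integers $0\le s_1,s_2\le p-1$,
\begin{equation}\label{3.2}
\|R_\eps(\zeta)-R_0(\zeta)\|_{\H^{-s_1}\to H^{s_2}(\O)}\le Cc(\varphi)^2\eps|\zeta|^{-1+(s_1+s_2+1)/2p}.
\end{equation}
For $0<\eps\le1$ we also have
\begin{multline}\label{3.3}
\|R_\eps(\zeta)-R_0(\zeta)-\eps^pK(\zeta;\eps)\|_{L_2\to H^p}+\|g^\eps b(\D)R_\eps(\zeta)-\wt g^\eps J_\eps b(\D)R_0(\zeta)\|_{L_2\to L_2}\\
\le C\bigl(c(\varphi)\eps^{1/2}|\zeta|^{-1/2+1/4p}+c(\varphi)^2\eps|\zeta|^{-1/2+1/2p}\bigr).
\end{multline}
\end{theorem}

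\begin{theorem}\label{T3}
Let $\dagger=N$.

$1^\circ$. Let $p\ge1$ and $0<\kappa\le1$; if $\kappa<1$, let $d\ge3$. There are a bounded domain of class $C^{0,\kappa}$ and a scalar operator \eqref{0.1} with smooth $g$, satisfying Condition~\textup{\ref{cond}}, such that
\[
\limsup_{\eps\to0}\eps^{-\kappa}\|R_\eps(-1)-R_0(-1)\|_{L_2\to L_2}>0.
\]

$2^\circ$. There is a second order operator in a cube of $\R^3$, with smooth $g$ and with $b$ satisfying \eqref{1.1} but not \eqref{1.4}, such that $\|R_\eps(-1)-R_0(-1)\|_{L_2\to L_2}\ge1/6$ for all $\eps>0$. Here the operators are defined by the closures of the forms.
\end{theorem}

\subsection{The first step. Reduction to the effective problem}
For $\sg,\sg'\in L_2(\R^d;\C^m)$ put
\[
Q_\eps(\sg,\sg')=\max_{j,k,k'}\bigl|\bigl(\partial_j(\rho_\eps*\sigma_k),\rho_\eps*\sigma'_{k'}\bigr)\bigr|,
\]
where $\sigma_k$ and $\sigma'_{k'}$ are the components. Given $\F\in\H^{1-p}$, let
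\begin{gather*}
\u_\eps=R_\eps(-1)\F,\quad\u_0=R_0(-1)\F,\quad\sg=b(\D)\u_0,\quad\f=J_\eps\sg,\quad\v_\eps=\u_0+\eps^p\Lambda^\eps\f,\\
\omega=\omega_\eps(\sg),\qquad\N=\|\F\|_{\H^{1-p}}+\|\u_0\|+\|\sg\|.
\end{gather*}
The same objects for a second functional $\F'$ are marked with primes.

\begin{proposition}\label{red}
Let $\O$ be any bounded domain in which Condition~\textup{\ref{cond}} holds, and let $0<\eps\le1$. Then
\begin{gather}
\|b(\D)(\u_\eps-\v_\eps)\|+\|\u_\eps-\v_\eps\|\le C(\omega+\eps^p\|\sg\|),\qquad\|g^\eps b(\D)\v_\eps-\wt g^\eps\f\|\le C\omega,\label{3.4}\\
|(\u_\eps-\u_0,\F')|\le C\bigl(\omega\omega'+\eps\N\N'+\eps Q_\eps(\sg,\sg')\bigr).\label{3.5}
\end{gather}
The constants depend neither on $\O$ nor on $C_0$.
\end{proposition}

\begin{proof}
Since $\f\in C_0^\infty(\O)$, we have $\v_\eps\in\V_\dagger(\O)$. By the Leibniz rule,
\begin{equation}\label{3.6}
b(\D)\v_\eps=(b(\D)\Lambda+\mathbf 1_m)^\eps\f+\mathbf r+\mathbf e,\qquad\mathbf r=\sg-\f,\qquad\mathbf e=\sum_{1\le|\gamma|\le p}\Lambda_\gamma^\eps\,\eps^{|\gamma|}\D^\gamma\f,
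\end{equation}
where $\Lambda_\gamma\in L_2(\Omega)$ are linear combinations of derivatives of $\Lambda$. In the same way, \eqref{2.4} gives
\[
\eps^l\,\Xi(\D)(\Psi^\eps\f)=(\wt g^\eps-g^0)\f+\mathbf d,\qquad\mathbf d=\sum_{1\le|\gamma|\le l}\Psi_\gamma^\eps\,\eps^{|\gamma|}\D^\gamma\f,
\]
where $\Psi_\gamma\in L_2(\Omega)$ and $\Av(\Psi_\gamma)=0$. The left-hand side has compact support in $\O$ and is annihilated by $b(\D)^*$. Therefore
\begin{equation}\label{3.7}
((\wt g^\eps-g^0)\f,b(\D)\ps)=-(\mathbf d,b(\D)\ps),\qquad\ps\in H^p(\O).
\end{equation}
By \eqref{2.2}, $\|\mathbf r\|+\|\mathbf e\|+\|\mathbf d\|\le C\omega$. With \eqref{3.6}, this proves the second estimate in \eqref{3.4}.

Put $\mathfrak a[\u,\v]=a_\eps[\u,\v]+(\u,\v)$. For $\ps\in\V_\dagger(\O)$, the equations for $\u_\eps$ and $\u_0$ and relations \eqref{3.6}, \eqref{3.7} give
\[
\mathfrak a[\v_\eps-\u_\eps,\ps]=\bigl((g^\eps-g^0)\mathbf r+g^\eps\mathbf e-\mathbf d,\,b(\D)\ps\bigr)+(\eps^p\Lambda^\eps\f,\ps).
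\]
Taking $\ps=\v_\eps-\u_\eps$, we get the first estimate in \eqref{3.4}.

To prove \eqref{3.5}, we use the identity
\begin{align*}
(\u_\eps-\u_0,\F')={}&\mathfrak a[\u_\eps-\v_\eps,\u'_\eps-\v'_\eps]+(\F,\v'_\eps-\u'_0)+(\v_\eps-\u_0,\F')\\
&+\bigl((\u_0,\u_0')-(\v_\eps,\v'_\eps)\bigr)+\bigl((g^0\sg,\sg')-a_\eps[\v_\eps,\v'_\eps]\bigr).
\end{align*}
It is checked by expanding the first term on the right and noting that $(\F,\u_0')=(g^0\sg,\sg')+(\u_0,\u_0')$. By \eqref{3.4} and \eqref{2.3}, the first four terms are $O(\omega\omega'+\eps\N\N')$.

It remains to estimate the last term. We write $\approx$ for equality up to $O(\omega\omega')$. By \eqref{3.6},
\[
a_\eps[\v_\eps,\v'_\eps]\approx\bigl(\wt g^\eps\f,(b(\D)\Lambda+\mathbf 1_m)^\eps\f'\bigr)+(\wt g^\eps\f,\mathbf r')+(\mathbf r,\wt g^\eps\f')+(\mathbf e,\wt g^\eps\f')+(\wt g^\eps\f,\mathbf e').
\]
By Lemma~\ref{L2} and \eqref{1.2}, the first term is $\approx(g^0\f,\f')$. The same lemma gives $((\wt g^\eps-g^0)\f,\f')\approx0$ and $(\mathbf d,\f')\approx0$. Hence \eqref{3.7} with $\ps=\u_0'$ yields
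\[
((\wt g^\eps-g^0)\f,\mathbf r')\approx((\wt g^\eps-g^0)\f,\sg')=-(\mathbf d,\f')-(\mathbf d,\mathbf r')\approx0.
\]
The third term is symmetric to the second. So the sum of the first three terms is
\[
\approx(g^0\f,\f')+(g^0\f,\mathbf r')+(g^0\mathbf r,\f')\approx(g^0\sg,\sg').
\]
By Lemma~\ref{L2} once more,
\[
(\mathbf e,\wt g^\eps\f')\approx\sum_{1\le|\gamma|\le p}\eps^{|\gamma|}\bigl(\Av(\wt g^*\Lambda_\gamma)\D^\gamma\f,\f'\bigr).
\]
If $|\gamma|\ge2$, we move one derivative to $\f'$; by \eqref{2.2} the term is $\approx0$. If $|\gamma|=1$, we replace $\f,\f'$ by $\rho_\eps*\sg,\rho_\eps*\sg'$. The differences have norms at most $\omega$ and $\omega'$, and each time the derivative can be put on the other factor. By Lemma~\ref{L1} the error is $O(\omega\omega')$, and what is left is $O(\eps Q_\eps(\sg,\sg'))$. The term $(\wt g^\eps\f,\mathbf e')$ is symmetric.
\end{proof}

\section{The second step. Translation estimates}

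\subsection{Localization}\label{sec4.1}
Let $\O$ be of type $(\kappa,r,M)$ and satisfy Condition~\ref{cond}. Let $\F$ be given by \eqref{0.4} with $s=p-1$. Let $\lambda\ge1$, $\u_0=R_0(-\lambda)\F$, and $\sg=b(\D)\u_0$. Take a ball $B=B_i$ meeting $\O$, the function $\eta=\eta_i$, and the corresponding graph domain $\G$. Put
\[
\z=\eta\u_0,\qquad\q=[b(\D),\eta]\u_0,\qquad\s=\eta\sg,
\]
where the brackets denote the commutator. Then $\z\in\V_\dagger(\G)$ and $\q\in H^1(\G)$; if $\dagger=D$, then $\q\in H_0^1(\G)$. The function $\s$ vanishes outside $\G$. Testing the equation for $\u_0$ with $\eta\ps$, we get
\begin{gather}
\s=b(\D)\z-\q\ \text{ in }\G,\qquad(g^0\s,b(\D)\ps)=\ell(\ps),\quad\ps\in\V_\dagger(\G),\label{4.1}\\
\ell(\ps):=(\F-\lambda\u_0,\eta\ps)-(g^0\sg,[b(\D),\eta]\ps).\notag
\end{gather}
For $\lambda=1$ put $\N_B^2=\|\u_0\|^2_{H^p(\O\cap B)}+\sum_\beta\|\F_\beta\|^2_{L_2(\O\cap B)}$. In this case
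\begin{equation}\label{4.2}
\ell(\ps)=\sum_{|\beta|\le p-1}(\f_\beta,\D^\beta\ps),\qquad\sum_\beta\|\f_\beta\|_{L_2(\G)}+\|\z\|_{H^p(\G)}+\|\q\|_{H^1(\G)}\le C\N_B,
\end{equation}
with $\f_\beta$ supported in $\frac12B$. The energy estimate gives
\begin{equation}\label{4.3}
\sum_i\N_{B_i}^2\le C\sum_\beta\|\F_\beta\|^2.
\end{equation}

\subsection{Estimates for $\omega_\eps$}

\begin{lemma}\label{L4}
For $0<\delta\le1$ put $I_\delta=\mm_\delta(\s)^2+\int_{\dist(x,\partial\G)\le\delta}|\s|^2\,dx$.

\textup{(a)} If $\lambda=1$, then $I_\delta\le C\delta^\kappa\N_B^2$.

\textup{(b)} If $\F\in L_2(\O)$, then $I_\delta\le C\delta^\kappa\lambda^{-1+1/2p}\|\F\|^2$.
\end{lemma}

\begin{proof}
Put $t=2M\delta^\kappa$, and let $|h|\le\delta$. For $x\in\G$, the broken line through $x$, $x+te$, $x+te+h$ lies in $\G$. If $\dagger=N$, let $T=T_{te+h}$ act on functions in $\G$. If $\dagger=D$, let $T=T_{-te-h}$ act on their extensions by zero. In both cases $T$ is a contraction in $L_2(\G)$ that preserves $\V_\dagger(\G)$ and commutes with differentiation there. Moreover,
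\begin{equation}\label{4.4}
\|(I-T)w\|_{L_2(\G)}\le2t\|\nabla w\|_{L_2(\G)}
\end{equation}
for $w\in H^1(\G)$ in the first case and for $w\in H^1_0(\G)$ in the second.

Translations are unitary in $L_2(\R^d)$, and $\s=0$ outside $\G$. Hence, by \eqref{4.1},
\begin{align*}
\|(g^0)^{1/2}(T_{te+h}\s-\s)\|^2_{L_2(\R^d)}&=2\re\,(g^0\s,(I-T)\s)_{L_2(\G)}\\
&=2\re\bigl\{\ell((I-T)\z)-(g^0\s,(I-T)\q)\bigr\}.
\end{align*}
In case (a), this is at most $Ct\N_B^2$ by \eqref{4.2} and \eqref{4.4}.

In case (b), we have $\|\u_0\|\le\lambda^{-1}\|\F\|$ and $\|\u_0\|_{H^p}\le C\lambda^{-1/2}\|\F\|$. So the same expression is at most
\[
C\|\F\|\,\|(I-T)\z\|+Ct\lambda^{-1}\|\F\|^2.
\]
The operator $T-I$ generates a contraction semigroup. It therefore satisfies the Landau inequality $\|(T-I)w\|^2\le4\|w\|\|(T-I)^2w\|$; see \cite{KR}. Iterating this and using \eqref{4.4}, we obtain
\[
\|(I-T)\z\|\le C\|\z\|^{1-1/p}\|(I-T)^p\z\|^{1/p}\le Ct\lambda^{-1+1/2p}\|\F\|.
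\]

Thus in both cases $\|T_{te+h}\s-\s\|^2$ obeys the bound claimed for $I_\delta$. Now
\[
\|T_h\s-\s\|\le\|T_{te+h}\s-\s\|+\|T_{te}\s-\s\|.
\]
Finally, if $x\in\G$ and $\dist(x,\partial\G)\le\delta$, then $x-te\notin\G$. Hence the integral in $I_\delta$ does not exceed $\|T_{te}\s-\s\|^2$.
\end{proof}

\begin{corollary}\label{C4}
Let $0<\eps\le1$.

\textup{(a)} If $\lambda=1$, then $\omega_\eps(\sg)^2\le C\eps^\kappa\|\F\|^2_{\H^{1-p}}$.

\textup{(b)} If $\kappa<1$ and $\F\in L_2(\O)$, then $\omega_\eps(\sg)^2\le C\eps^\kappa\lambda^{-1+1/2p}\|\F\|^2$.
\end{corollary}

\begin{proof}
If $4r_1\eps\ge r$, use $\omega_\eps(\sg)\le3\|\sg\|$. Otherwise, write $\sg=\sum\eta_i\s_i$ with $\s_i=\eta_i\sg$, and apply the lemma with $\delta=2r_1\eps<r/2$. A point of $\frac12B_i$ within distance $\delta$ of $\partial\O$ is within that distance of $\partial\G$. Since the balls have bounded overlap, $\omega_\eps(\sg)^2\le C\sum_iI_{\delta,i}+C\eps^2\|\sg\|^2$. In case (a) we sum by \eqref{4.3}. In case (b) the constant may depend on the number of balls.
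\end{proof}

\section{The third step. A bilinear estimate in Lipschitz domains}

\begin{proposition}\label{bil}
Let $\O$ be a bounded Lipschitz domain in which Condition~\textup{\ref{cond}} holds. Let $\sg=b(\D)R_0(-1)\F$ and $\sg'=b(\D)R_0(-1)\F'$. Then
\[
Q_\eps(\sg,\sg')\le C\|\F\|_{\H^{1-p}}\|\F'\|_{\H^{1-p}},\qquad0<\eps\le1.
\]
The constant depends on the domain only through $r$ and $M$.
\end{proposition}

In Subsections \ref{sec5.1}--\ref{sec5.3} we assume that $\O$ is a $C^\infty$-domain of type $(1,r,M)$ and that all $\F_\beta,\F'_\beta$ lie in $C_0^\infty(\O)$. The constants will not depend on this extra smoothness. We use the notation of Subsection~\ref{sec4.1} with $\lambda=1$. By (B), the functions $\z$, $\q$, $\f_\beta$, and $\s|_\G$ are restrictions to $\G$ of functions in $C_0^\infty(B)$. Dividing the estimate of Lemma~\ref{L4}(a) by $\delta$ and letting $\delta\to0$, we find that the interior trace of $\s$ satisfies
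\begin{equation}\label{5.1}
\|\s\|_{L_2(\partial\G)}\le C\N_B .
\end{equation}

\subsection{The Rellich identity for primitives}\label{sec5.1}
We first remove the rough part of the right-hand side. Let $L(\xi)=b^+(\xi)g^0b(\xi)$. By \eqref{4.1},
\[
L(\D)\z=\sum\D^\beta\f_\beta+b(\D)^*g^0\q\quad\text{in }\G.
\]
Apply Stein's extension operator for $\G$ to $\f_\beta$ and $\q$, and multiply by a cut-off function. This extends $L(\D)\z$ to a function $\wt\f\in C_0^\infty(B)$ with $\|\wt\f\|_{H^{1-p}(\R^d)}\le C\N_B$. Let $\mathcal E$ be a fundamental solution of $L(\D)$, cut off smoothly to the unit ball. Then $L(\D)\mathcal E=\delta_0\mathbf 1_n+\mathcal R$ with $\mathcal R\in C_0^\infty$, and $|\wh{\mathcal E}(\xi)|\le C(1+|\xi|)^{-2p}$. Put
\[
\z_1=\mathcal E*\wt\f,\qquad\y=\z-\z_1,\qquad\w=b(\D)\y,\qquad\s_1=b(\D)\z_1-\q,\qquad\mathbf h=-\mathcal R*\wt\f.
\]
These functions are supported in the ball $B^*$ of radius $2$ concentric with $B$. In $\G$ we have
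\begin{equation}\label{5.2}
\s=\w+\s_1,\qquad L(\D)\y=\mathbf h,
\end{equation}
and for every $k$
\begin{equation}\label{5.3}
\|\z_1\|_{H^{p+1}(\R^d)}+\|\y\|_{H^p(\G)}+\|\s_1\|_{H^1(\G)}+\|\mathbf h\|_{C^k}\le C_k\N_B .
\end{equation}

For a unit vector $\theta\in\mathcal C$ and $1\le j\le d$ put
\[
\v_{j,\theta}(x)=\int_0^\infty\partial_j\y(x+t\theta)\,dt,\qquad x\in\overline\G.
\]
By \eqref{2.5}, the points $x\in\overline\G$ for which $x+\mathcal C$ meets $B^*$ lie in a ball of radius $C$. All functions on $\overline\G$ considered below are smooth and vanish outside this ball.

\begin{lemma}\label{rel}
We have $\|b(\D)\v_{j,\theta}\|_{L_2(\partial\G)}\le C\N_B$ uniformly in $\theta$.
\end{lemma}

\begin{proof}
Write $\v=\v_{j,\theta}$. If $U$ is a ball of radius $t$ with $2U\subset\G$, the interior elliptic estimate gives
\[
t\|\nabla\partial^\alpha\y\|_{L_2(U)}\le C\bigl(\|\partial^\alpha\y\|_{L_2(2U)}+t^{2p}\|\partial^\alpha\mathbf h\|_{L_2(2U)}\bigr).
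\]
Summing over a Whitney covering of $\G\cap B^*$, we get $\|\dist(\cdot,\partial\G)\nabla\partial^\alpha\y\|_{L_2(\G)}\le C\N_B$ for $|\alpha|\le p$. Each line parallel to $\theta$ meets $\G$ in a ray. On these rays we apply Hardy's inequality $\|\int_t^\infty w\|_{L_2(\R_+)}\le2\|tw\|_{L_2(\R_+)}$. By \eqref{2.5}, the result is
\begin{equation}\label{5.4}
\|\v\|_{H^p(\G)}\le C\N_B .
\end{equation}

Put $Y=\|b(\D)\v\|_{L_2(\partial\G)}$; this number is finite. Since $\partial_\theta\v=-\partial_j\y$, the divergence theorem and \eqref{2.5} give
\begin{equation}\label{5.5}
cY^2\le-\int_{\partial\G}\langle\theta,\nu\rangle\langle g^0b(\D)\v,b(\D)\v\rangle\,dS=2\re\,(g^0\partial_j\w,b(\D)\v)_{L_2(\G)}.
\end{equation}
By \eqref{5.3} and \eqref{5.4}, we may replace $\w$ here by $\s$ or by $b(\D)\z$ with an error $O(\N_B^2)$.

Let $\dagger=N$. Then $\partial_j\v$ is an admissible test function in \eqref{4.1}, and
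\[
(g^0\partial_j\s,b(\D)\v)_{L_2(\G)}=\int_{\partial\G}\nu_j\langle g^0\s,b(\D)\v\rangle\,dS-\ell(\partial_j\v).
\]
By \eqref{5.1}, \eqref{4.2}, and \eqref{5.4}, this is $O(\N_BY+\N_B^2)$.

Let $\dagger=D$. On $\partial\G$ the derivatives of $\z$ of order less than $p$ vanish, $\q=0$, and $\partial^\alpha\z=\nu^\alpha\partial_\nu^p\z$ for $|\alpha|=p$. So $\s=(-i)^pb(\nu)\partial_\nu^p\z$ there, and \eqref{1.1} gives $|\nabla^p\z|\le C|\s|$ on $\partial\G$. Integrate by parts $p$ times in $(g^0b(\D)\partial_j\z,b(\D)\v)_{L_2(\G)}$. Only the first step produces a boundary term, and by \eqref{5.1} it is $O(\N_BY)$. The remaining term is $(\partial_j\z,L(\D)\v)$. It is $O(\N_B^2)$, since $L(\D)\v=\int_0^\infty\partial_j\mathbf h(\cdot+t\theta)\,dt$.

In both cases \eqref{5.5} yields $Y^2\le C(\N_BY+\N_B^2)$.
\end{proof}

\subsection{Representation by layer potentials}

\begin{lemma}\label{rep}
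For $\xi\ne0$ we have a representation with a bounded number of terms
\begin{equation}\label{5.6}
\wh\s(\xi)=\sum_\iota k_\iota(\xi)\bigl(\wh\mu_\iota(\xi)+\wh h_\iota(\xi)\bigr).
\end{equation}
The scalar functions $k_\iota$ depend only on $L$. They are smooth outside $0$, odd, and homogeneous of degree $-1$. The measures $\mu_\iota=\phi_\iota\,dS$ on $\partial\G$ and the functions $h_\iota$ are supported in a ball of radius $C$, and $\|\phi_\iota\|_{L_2(\partial\G)}+\|h_\iota\|_{L_2(\R^d)}\le C\N_B$.
\end{lemma}

\begin{proof}
Let $\chi=\chi_\G$, so that $\s=\chi\w+\chi\s_1$. We have $\partial_j(\chi\s_1)=\chi\partial_j\s_1-\nu_j\s_1\,dS$. By \eqref{5.3} and the trace theorem, $\chi\s_1$ has the required form, with the multipliers $-i\xi_j|\xi|^{-2}$.

Let $E(\xi)=\det L(\xi)$. This is an elliptic homogeneous polynomial of even degree $l=2pn$. By \eqref{5.2}, $E(\D)\w=b(\D)(\adj L)(\D)\mathbf h$ in $\G$. Formula \eqref{2.6} with $k=l-1$ gives
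\[
\w=\sum_{|\beta|=l-1}\partial^\beta S_\beta,\qquad S_\beta=P_\beta\star\w.
\]
Then $E(\D)S_\beta=P_\beta\star E(\D)\w$, and so $\|E(\D)S_\beta\|_{L_2(\G)}\le C\N_B$ by \eqref{5.3}. For $|\gamma|=l-1$, formula \eqref{2.7} shows that $\partial^\gamma S_\beta=\int P'(\theta)\,b(\D)\v_{j,\theta}\,d\theta$ with some $j$ and some $P'\in\mathcal P_1$. Hence, by Lemma~\ref{rel},
\begin{equation}\label{5.7}
\|\partial^\gamma S_\beta\|_{L_2(\partial\G)}\le C\N_B,\qquad|\gamma|=l-1.
\end{equation}

For $|\gamma|=|\gamma'|=l-1$ we have
\[
\partial^\gamma\partial_j(\chi\partial^{\gamma'}S_\beta)-\partial^\gamma(\chi\partial_j\partial^{\gamma'}S_\beta)=-\partial^\gamma(\nu_j\partial^{\gamma'}S_\beta\,dS).
\]
Let $|\alpha|=l$. We pass from $\partial^\alpha(\chi\partial^\beta S_\beta)$ to $\partial^\beta(\chi\partial^\alpha S_\beta)$ by using this identity $2l-1$ times. The steps alternate: one factor of $\partial^\alpha$ is moved inside, then one factor of $\partial^\beta$ is moved outside. Summing over $\alpha$ and $\beta$, we arrive at
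\[
E(\D)(\chi\w)=\sum_{|\gamma|=l-1}\partial^\gamma\bigl(\chi E(\D)S_\gamma+\phi_\gamma\,dS\bigr),
\]
where $\|\phi_\gamma\|_{L_2(\partial\G)}\le C\N_B$ by \eqref{5.7}. This is the required form for $\chi\w$, with the multipliers $(i\xi)^\gamma/E(\xi)$. They are odd because $l$ is even.
\end{proof}

\subsection{The local estimate}\label{sec5.3}

\begin{lemma}\label{loc}
Let $\s=\eta\sg$ and $\s'=\eta\sg'$. Then $Q_\eps(\s,\s')\le C\N_B\N_B'$.
\end{lemma}

\begin{proof}
Let $s$ and $s'$ be components of $\s$ and $\s'$. We have to estimate $\int\xi_j|\wh\rho(\eps\xi)|^2\,\wh s\,\overline{\wh{s'}}\,d\xi$. According to \eqref{5.6}, write $\wh s=X+Z$, where $X$ collects the terms with measures and $Z$ those with functions. Then
\[
\wh s\,\overline{\wh{s'}}=X\overline{X'}+Z\overline{\wh{s'}}+\wh s\,\overline{Z'}-Z\overline{Z'}.
\]
Clearly, $\||\xi|Z\|\le C\N_B$. Since $|\wh h_\iota|\le C\N_B$ and $d\ge2$, also $\||\xi|^{1/2}Z\|\le C\N_B$. Hence the last three terms contribute $O(\N_B\N_B')$.

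The first term gives a bounded number of integrals
\[
\int k(\xi)|\wh\rho(\eps\xi)|^2\,\wh\mu(\xi)\overline{\wh{\mu'}(\xi)}\,d\xi,\qquad k=\xi_jk_\iota\overline{k_{\iota'}}.
\]
The function $k$ is a product of three odd functions, so it is odd, and it is homogeneous of degree $-1$. Its inverse Fourier transform $\mathcal K$ is odd, smooth outside $0$, and homogeneous of degree $1-d$. Let $\varrho=\rho*\rho(-\,\cdot)$. Up to a constant factor, the integral equals
\[
\iint(\varrho_\eps*\mathcal K)(x-y)\,d\mu(y)\,\overline{d\mu'(x)}.
\]
Since $\varrho\in C_0^\infty$ and $\int\varrho=1$,
\[
\bigl|\varrho_\eps*\mathcal K(x)-\mathcal K(x)\chi_{\{|x|>\eps\}}\bigr|\le C\eps(\eps+|x|)^{-d}.
\]
By the Schur test, the right-hand side defines uniformly bounded operators in $L_2(\partial\G)$. It remains to apply (C).
\end{proof}

\subsection{Proof of Proposition \ref{bil}}
First let $\O$ and the data be smooth. The forms in the definition of $Q_\eps$ have the kernels $(\partial_j\varrho_\eps)(x-y)$. We have
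\[
\Bigl|1-\sum_i\eta_i(x)\eta_i(y)\Bigr|\le C|x-y|,\qquad\int|x|\,|\nabla\varrho_\eps(x)|\,dx\le C.
\]
Hence, by Lemma~\ref{loc} and \eqref{4.3},
\begin{equation}\label{5.8}
Q_\eps(\sg,\sg')\le\sum_iQ_\eps(\eta_i\sg,\eta_i\sg')+C\|\sg\|\|\sg'\|\le C\Bigl(\sum\|\F_\beta\|^2\Bigr)^{1/2}\Bigl(\sum\|\F'_\beta\|^2\Bigr)^{1/2}.
\end{equation}

Now let $\O$ be Lipschitz, and let still $\F_\beta,\F'_\beta\in C_0^\infty(\O)$. Take the domains $\O^{(k)}$ from (A), and let $\u^{(k)}$ solve the effective problem in $\O^{(k)}$ with the same $\F_\beta$. The constant in \eqref{1.3} is uniform in $k$; for $\dagger=N$ this is Lemma~\ref{korn}. So the norms $\|\u^{(k)}\|_{H^p(\O^{(k)})}$ are bounded. Along a subsequence, the functions $\D^\alpha\u^{(k)}$, $|\alpha|\le p$, extended by zero, converge weakly in $L_2(\O)$ to $\D^\alpha\u$ for some $\u\in\V_\dagger(\O)$.

We can pass to the limit in the integral identity, with test functions in $H^p(\O)$ if $\dagger=N$ and in $C_0^\infty(\O)$ if $\dagger=D$. Thus $\u=\u_0$, and $\sg^{(k)}\to\sg$ weakly. The same applies to $\sg'$. For fixed $\eps$, convolution with $\rho_\eps$ is compact from $L_2(\O)$ to $H^1(\R^d)$, so \eqref{5.8} passes to the limit. Finally, for fixed $\eps$ it extends by continuity to all $\F_\beta,\F'_\beta\in L_2(\O)$. \qed

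\section{Completion of the proofs of Theorems \ref{T1} and \ref{T2}}

\subsection{Scaling and a resolvent identity}
Put $\lambda=|\zeta|$, $\tau=\lambda^{1/2p}\ge1$, and $(U\u)(y)=\tau^{-d/2}\u(y/\tau)$. Mark the operators in $\tau\O$ by the superscript $\tau$. Then
\begin{equation}\label{6.1}
R_\eps(\zeta)=\lambda^{-1}U^{-1}R^\tau_{\eps\tau}(e^{i\varphi})U,\qquad R_0(\zeta)=\lambda^{-1}U^{-1}R_0^\tau(e^{i\varphi})U,
\end{equation}
and $\eps^pK(\zeta;\eps)$ transforms in the same way. The norm of $U^{-1}$ in $H^s$ and the norm of $U$ in $\H^{-s}$ do not exceed $\tau^s$.

As in \cite{Su}, we move the spectral parameter to the negative axis by the identity
\begin{equation}\label{6.2}
R_\eps(\zeta)-R_0(\zeta)=W_\eps\bigl(R_\eps(-\lambda)-R_0(-\lambda)\bigr)W_0,
\end{equation}
where $W_\eps=I+(\zeta+\lambda)R_\eps(\zeta)$ and $W_0=I+(\zeta+\lambda)R_0(\zeta)$. The $L_2$-norms of $W_\eps$ and $W_0$ are at most $\sup_{x\ge0}(x+\lambda)/|x-\zeta|\le2c(\varphi)$.

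\subsection{Proof of Theorem \ref{T2}}
First let $|\zeta|=1$. For $\eps\le1$, estimate \eqref{3.5}, Corollary~\ref{C4}(a), and Proposition~\ref{bil} give
\begin{equation}\label{6.3}
\|R_\eps(-1)-R_0(-1)\|_{\H^{1-p}\to H^{p-1}}\le C\eps.
\end{equation}
For $\eps>1$ this follows from the energy estimate. Next, $R_\eps(\zeta)=R_\eps(-1)W_\eps$, so $\|R_\eps(\zeta)\|_{L_2\to H^p}\le Cc(\varphi)$, and the same holds for $R_0(\zeta)$. Hence the norm of $W_\eps$ in $H^{p-1}(\O)$ is at most $Cc(\varphi)$. By duality, so is the norm of $W_0$ in $\H^{1-p}$. Now \eqref{6.2} and \eqref{6.3} give \eqref{3.2} for $|\zeta|=1$. The constant is the same for all the domains $\tau\O$, and \eqref{6.1} yields \eqref{3.2} in general.

Let $|\zeta|=1$ and $\eps\le1$. By \eqref{6.2},
\begin{align*}
R_\eps(\zeta)-R_0(\zeta)-\eps^pK(\zeta;\eps)={}&\bigl(R_\eps(-1)-R_0(-1)-\eps^pK(-1;\eps)\bigr)W_0\\
&+(\zeta+1)R_\eps(\zeta)\bigl(R_\eps(-1)-R_0(-1)\bigr)W_0.
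\end{align*}
By \eqref{3.4}, \eqref{1.3}, Corollary~\ref{C4}(a), and \eqref{6.3}, the $(L_2\to H^p)$-norm of this operator is at most $C(c(\varphi)\eps^{1/2}+c(\varphi)^2\eps)$. The bound for the flux then follows from the second estimate in \eqref{3.4}, applied with $W_0\F$ in place of $\F$. By scaling, \eqref{3.3} holds whenever $\eps\tau\le1$.

If $\eps\le1<\eps\tau$, we estimate each operator in \eqref{3.3} separately. By the energy estimate, \eqref{2.3}, and Lemma~\ref{L1}, their norms are at most $Cc(\varphi)\lambda^{-1/2}\le Cc(\varphi)(\eps\tau)^{1/2}\lambda^{-1/2}$. \qed

\subsection{Proof of Theorem \ref{T1}}
The case $\kappa=1$ is contained in Theorem~\ref{T2}, so let $\kappa<1$. By \eqref{6.2} it suffices to consider $\zeta=-\lambda$. If $\eps\tau>1$, then $\eps^\kappa\tau>1$, and the trivial bound $2/\lambda$ is enough.

Let $\eps\tau\le1$ and $\|\F\|=\|\F'\|=1$. Put $\sg=b(\D)R_0(-\lambda)\F$ and $\sg'=b(\D)R_0(-\lambda)\F'$. We apply \eqref{3.5} in $\tau\O$ to $U\F$ and $U\F'$. Its constant does not depend on the domain, and $\N,\N'\le C$ by the energy identity. Returning to $\O$, we get
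\[
\bigl|\bigl((R_\eps(-\lambda)-R_0(-\lambda))\F,\F'\bigr)\bigr|\le C\bigl(\omega_\eps(\sg)\omega_\eps(\sg')+\eps\tau\lambda^{-1}+\eps Q_\eps(\sg,\sg')\bigr).
\]
By Corollary~\ref{C4}(b), the first two terms are $O(\eps^\kappa\tau\lambda^{-1})$. The same corollary and \eqref{2.1} give
\[
\int_{|\xi|\ge2^k}\bigl(|\wh\sg|^2+|\wh{\sg'}|^2\bigr)d\xi\le C2^{-k\kappa}\tau\lambda^{-1},\qquad k\ge0.
\]
Also $\|\sg\|\|\sg'\|\le C\lambda^{-1}$ and $|\wh\rho(\eps\xi)|^2\le C(1+\eps|\xi|)^{-1}$. Summing over dyadic annuli, we find
\[
\eps Q_\eps(\sg,\sg')\le C\tau\lambda^{-1}\sum_{k\ge0}\frac{\eps2^{k(1-\kappa)}}{1+\eps2^k}\le C\eps^\kappa\tau\lambda^{-1}.
\]
This proves \eqref{3.1}. \qed

\begin{remark}
\textup{1)} Identity \eqref{6.2} with $\lambda=1$ holds at every point $\zeta$ that is regular for both operators, and $R_\eps(-1)-R_0(-1)$ vanishes on their common kernel. Hence
\[
\|R_\eps(\zeta)-R_0(\zeta)\|_{L_2\to L_2}\le C\eps^\kappa\sup_x\frac{(x+1)^2}{|x-\zeta|^2},
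\]
where $x$ runs over the nonzero eigenvalues of the two operators. This covers the other ranges of $\zeta$ considered in \cite{Su}.

\textup{2)} Let $\lambda_{k,\eps}$ and $\lambda_k^0$ be the $k$th eigenvalues of $A_{\dagger,\eps}$ and $A_\dagger^0$. Comparison of the forms gives $\lambda_{k,\eps}\le C\lambda_k^0$. By \eqref{3.1} with $\zeta=-1-\lambda_k^0$ and the minimax principle, $|\lambda_{k,\eps}-\lambda_k^0|\le C\eps^\kappa(1+\lambda_k^0)^{1+1/2p}$ uniformly in $k$.
\end{remark}

\section{Sharpness. Proof of Theorem \ref{T3}}

In both examples $\Gamma=2\pi\mathbb Z^d$. We use the following consequence of the Cauchy inequality for the form $a_\eps+(\cdot,\cdot)$:
\begin{equation}\label{7.1}
(R_\eps(-1)F,F)\ge\bigl(1+a_\eps[F,F]\bigr)^{-1},\qquad F\in H^p(\O),\quad\|F\|=1.
\end{equation}

\subsection{The exponent}
Let $n=1$ and $b(\D)=(\D^\alpha)_{|\alpha|=p}$, so that Condition~\ref{cond} holds. Let $g$ be diagonal, with the entry $2-\cos x_2$ for $\alpha=(p,0,\dots,0)$ and with all other entries equal to $1$. Then $b(\D)^*g=0$. Hence $\Lambda=0$ and $g^0=\Av(g)$.

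Let $\O=(0,1)\times\O'$. Let $F=F(x_1)$ be a Neumann eigenfunction of $D_1^{2p}$ on $(0,1)$ with eigenvalue $\mu>0$, normalized in $L_2(\O)$. By Fubini's theorem,
\[
A_N^0F=2\mu F,\qquad a_\eps[F,F]=\mu(2-\delta_\eps),\qquad\delta_\eps:=|\O'|^{-1}\int_{\O'}\cos(x_2/\eps)\,dx_2\cdots dx_d .
\]
If $\delta_\eps\ge0$, then \eqref{7.1} gives
\[
\|R_\eps(-1)-R_0(-1)\|\ge\frac1{1+2\mu-\mu\delta_\eps}-\frac1{1+2\mu}\ge\frac{\mu\,\delta_\eps}{(1+2\mu)^2}.
\]
It remains to choose $\O'$ so that $\delta_\eps\ge c\eps^\kappa$ along a sequence $\eps\to0$.

For $\kappa=1$ take $\O'=(0,2\pi)^{d-1}$ and $\eps^{-1}=k+1/4$, $k\in\mathbb N$. Then $\delta_\eps=\eps/2\pi$.

For $\kappa<1$ take a nonzero function $0\le\eta\in C_0^\infty(0,2\pi)$, and put
\[
\vartheta(t)=C_1+\eta(t)\sum_{j\ge1}2^{-j\kappa}\cos2^jt,\qquad\O'=\{0<x_2<2\pi,\ 0<x_3<\vartheta(x_2)\}\times(0,1)^{d-3}.
\]
Here $C_1$ is so large that $\vartheta\ge1$. The Weierstrass function $\vartheta$ is H\"older continuous with exponent $\kappa$, and it is constant near $0$ and $2\pi$. Near the curved part of the boundary, $\O$ is given by the inequality $x_3<\vartheta(x_2)$ and possibly by some inequalities $\pm x_i>{\rm const}$ with $i\ne2,3$. It is a graph domain there in the direction $-e_3+\sum\pm e_i$, where $e_i$ are the coordinate vectors. Elsewhere it coincides locally with a box. So $\O$ is of class $C^{0,\kappa}$.

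For $j\ne k$ we have $|2^j\pm2^k|\ge2^{k-1}$. Since $\wh\eta$ decays rapidly,
\[
\int_0^{2\pi}\vartheta(t)\cos2^kt\,dt=2^{-k\kappa-1}\int\eta\,dt+O(2^{-2k}).
\]
Thus $\delta_\eps\ge c\eps^\kappa$ for $\eps=2^{-k}$ and large $k$. This proves $1^\circ$. We make no claim about sharpness for $\kappa<1$ in the plane or for the Dirichlet problem.

\subsection{The rank condition}
Let $\O=(0,\pi)^3$, $b(\D)=(D_1+iD_2,\,D_3)^{\mathsf T}$, and $g=\operatorname{diag}(1,\,2-\cos x_1)$. Then \eqref{1.1} holds, while $b(1,i,0)=0$. Again $\Lambda=0$, and $g^0=\operatorname{diag}(1,2)$.

Let $F_k$ be the function $e^{-k(x_1+ix_2)}\cos x_3$ normalized in $L_2(\O)$. Since $(D_1+iD_2)F_k=0$, we have $A_N^0F_k=2F_k$. As $k\to\infty$, the functions $F_k$ concentrate near $x_1=0$. Hence $a_\eps[F_k,F_k]\to1$ for each fixed $\eps$. By \eqref{7.1}, $\|R_\eps(-1)-R_0(-1)\|\ge\frac12-\frac13=\frac16$. This proves $2^\circ$. \qed

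\begin{thebibliography}{ZhPas}

\bibitem[BSu1]{BSu1} M.~Sh.~Birman, T.~A.~Suslina, \emph{Second order periodic differential operators. Threshold properties and homogenization}, St. Petersburg Math. J. \textbf{15} (2004), 639--714.

\bibitem[BSu2]{BSu2} M.~Sh.~Birman, T.~A.~Suslina, \emph{Homogenization with corrector term for periodic elliptic differential operators}, St. Petersburg Math. J. \textbf{17} (2006), 897--973.

\bibitem[CDM]{CDM} R.~R.~Coifman, G.~David, Y.~Meyer, \emph{La solution des conjectures de Calder\'on}, Adv. Math. \textbf{48} (1983), 144--148.

\bibitem[CMM]{CMM} R.~R.~Coifman, A.~McIntosh, Y.~Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. \textbf{116} (1982), 361--387.

\bibitem[Da]{Da} B.~E.~J.~Dahlberg, \emph{Poisson semigroups and singular integrals}, Proc. Amer. Math. Soc. \textbf{97} (1986), 41--48.

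\bibitem[KR]{KR} R.~R.~Kallman, G.-C.~Rota, \emph{On the inequality $\|f'\|^2\le4\|f\|\,\|f''\|$}, Inequalities II, Academic Press, 1970, 187--192.

\bibitem[KLS]{KLS} C.~E.~Kenig, F.~Lin, Z.~Shen, \emph{Convergence rates in $L^2$ for elliptic homogenization problems}, Arch. Ration. Mech. Anal. \textbf{203} (2012), 1009--1036.

\bibitem[KuSu]{KuSu} A.~A.~Kukushkin, T.~A.~Suslina, \emph{Homogenization of high order elliptic operators with periodic coefficients}, St. Petersburg Math. J. \textbf{28} (2017), 65--108.

\bibitem[Ne]{Ne} J.~Ne\v cas, \emph{Direct methods in the theory of elliptic equations}, Springer, 2012.

\bibitem[NSX]{NSX} W.~Niu, Z.~Shen, Y.~Xu, \emph{Convergence rates and interior estimates in homogenization of higher order elliptic systems}, arXiv:1706.02072.

\bibitem[NX]{NX} W.~Niu, Y.~Xu, \emph{Uniform boundary estimates in homogenization of higher order elliptic systems}, arXiv:1709.04097.

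\bibitem[Pas1]{Pas1} S.~E.~Pastukhova, \emph{On resolvent approximations of elliptic differential operators with periodic coefficients}, arXiv:2001.01701.

\bibitem[Pas2]{Pas2} S.~E.~Pastukhova, \emph{Improved homogenization estimates for high order elliptic systems}, arXiv:2208.00189.

\bibitem[PV]{PV} J.~Pipher, G.~C.~Verchota, \emph{Dilation invariant estimates and the boundary G\aa rding inequality for higher order elliptic operators}, Ann. of Math. \textbf{142} (1995), 1--38.

\bibitem[Sa]{Sa} G.~Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. \textbf{152} (1998), 176--201.

\bibitem[Se1]{Se1} N.~N.~Senik, \emph{Homogenization for locally periodic elliptic problems on a domain}, arXiv:2006.05856.

\bibitem[Se2]{Se2} N.~N.~Senik, \emph{Homogenization for piecewise locally periodic problems on a domain}, arXiv:2611.38763.

\bibitem[Sh]{Sh} Z.~Shen, \emph{Boundary estimates in elliptic homogenization}, Anal. PDE \textbf{10} (2017), 653--694.

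\bibitem[Sm]{Sm} K.~T.~Smith, \emph{Formulas to represent functions by their derivatives}, Math. Ann. \textbf{188} (1970), 53--77.

\bibitem[St]{St} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, 1970.

\bibitem[Su1]{SuD} T.~A.~Suslina, \emph{Homogenization of the Dirichlet problem for higher-order elliptic equations with periodic coefficients}, St. Petersburg Math. J. \textbf{29} (2018), 325--362.

\bibitem[Su2]{Su} T.~A.~Suslina, \emph{Homogenization of the Neumann problem for higher-order elliptic equations with periodic coefficients}, arXiv:1705.08295.

\bibitem[VS]{VS} J.~Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. \textbf{15} (2013), 877--921.

\bibitem[Ve]{Ve} G.~Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains}, J. Funct. Anal. \textbf{59} (1984), 572--611.

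\bibitem[Xu]{Xu} Q.~Xu, \emph{Convergence rates for general elliptic homogenization problems in Lipschitz domains}, arXiv:1512.04632.

\bibitem[ZhPas]{ZhPas} V.~V.~Zhikov, S.~E.~Pastukhova, \emph{On operator estimates for some problems in homogenization theory}, Russ. J. Math. Phys. \textbf{12} (2005), 515--524.

\end{thebibliography}
\end{document}
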